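\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\PB}{PB}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\BI}{\mathcal{BI}}
\newcommand{\SI}{\mathcal{SI}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\ia}{\hat\imath}
\newcommand{\p}[1]{\medskip\noindent{\bf #1.}}

\title{The level zero braid group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

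\begin{abstract}
The level $m$ braid group is the kernel of the mod $m$ reduction of the Burau representation at $t=-1$. Brendle and Margalit showed that the level four group is generated by the squares of all Dehn twists. We show that for $n\geq 7$ strands a single finite set of squares of Dehn twists, together with the $m$th powers of $\binom n2$ fixed half-twists, generates the level $m$ group for every $m\geq 0$. The bound on $n$ is sharp. The case $m=0$ implies that the hyperelliptic Torelli group is finitely generated in every genus $g\geq 3$, and it disproves a conjecture of Kordek and Margalit.
\end{abstract}

\maketitle

\section{Introduction}

Setting $t=-1$ in the unreduced Burau representation of the braid group gives a homomorphism $\rho:\B_n\to\GL_n(\Z)$. For $m\geq 0$, the level $m$ braid group $\B_n[m]$ consists of the braids $b$ with $\rho(b)\equiv I$ modulo $m$. The level zero group is the kernel of $\rho$. It is called the braid Torelli group and is denoted by $\BI_n$.

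We view $\B_n$ as the mapping class group of a disk $D_n$ with marked points $p_1,\dots,p_n$ on a horizontal line, and we write $T_c$ for the Dehn twist about a curve $c$. For $i<j$, let $\sigma_{ij}$ be the half-twist about the arc that joins $p_i$ to $p_j$ below the line. The $\sigma_i=\sigma_{i,i+1}$ are the usual generators of $\B_n$, and the $a_{ij}=\sigma_{ij}^2$ are Artin's generators of the pure braid group $\PB_n$.

Arnol'd \cite{arnold} showed that $\B_n[2]=\PB_n$. The main theorem of Brendle--Margalit \cite{BM} says that $\B_n[4]$ is generated by the squares of all Dehn twists and equals the group $\PB_n^2$ generated by all squares of pure braids. Brendle--Margalit--Putman \cite{BMP} proved that $\BI_n$ is generated by the $T_c^2$ with $c$ surrounding 3 or 5 marked points. Banerjee--Huxford \cite{BH} then proved that for $n\geq5$ and $m\geq1$ the group $\B_n[m]$ is generated by $\BI_n$ and the $m$th powers of all half-twists. These three generating sets are infinite. We replace them by one finite list that works at every level.

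\begin{main}
Let $n\geq 7$. There is a finite set $\mathcal C_n$ of curves in $D_n$, each surrounding 3 or 5 marked points, such that for every $m\geq 0$ we have
\[
\B_n[m]=\big\langle\, T_c^2\ \ (c\in\mathcal C_n),\quad \sigma_{ij}^m\ \ (1\leq i<j\leq n)\,\big\rangle .
\]
For $3\leq n\leq 6$ there is no such set.
\end{main}

At level four the listed generators are squares of Dehn twists. Since $\PB_n^2\leq\B_n[4]$ is immediate from Arnol'd's theorem, the Main Theorem contains both equalities of \cite{BM} for $n\geq 7$.

The heart of the matter is level zero. The hyperelliptic Torelli group $\SI_g$ is the subgroup of the Torelli group of a closed surface of genus $g$ that commutes with a fixed hyperelliptic involution. For $g\geq1$ we have $\BI_{2g+1}\cong\SI_g\times\Z$ \cite[Theorem 4.2]{BMpush}.

\begin{theorem}\label{thm:torelli}
The group $\BI_n$ is finitely generated if and only if $n\notin\{4,5,6\}$. The group $\SI_g$ is finitely generated if and only if $g\neq2$.
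\end{theorem}

The cases $n\leq6$ and $g\leq2$ are known. Indeed, $\BI_n$ is cyclic for $n\leq3$, while $\BI_4$, $\BI_5$, and $\BI_6$ surject onto free groups of infinite rank by work of Smythe \cite{smythe}, Mess \cite{mess}, and Brendle--Margalit \cite{BMpush}. For $g\geq3$, even the finite generation of $H_1(\SI_g;\Z)$ is listed as open in \cite{BMP}. Kordek--Margalit \cite[Section 1]{KM} conjectured that for each $n\geq 4$ the first Betti numbers of the $\B_n[m]$ are unbounded and $\BI_n$ is not finitely generated. By the Main Theorem, this fails for every $n\geq7$.

\begin{corollary}
For $n\geq7$, the minimal number of generators of $\B_n[m]$, and hence $\dim H_1(\B_n[m];\Q)$, is bounded independently of $m$.
\end{corollary}

Theorem~\ref{thm:torelli} is proved in Sections~\ref{sec:push}--\ref{sec:zero}, and the Main Theorem is deduced in Section~\ref{sec:level}. The proof uses compactness twice. It does not exhibit $\mathcal C_n$ or bound its size.

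\medskip

\noindent\emph{Related results.}
Johnson \cite{johnson} proved that the full Torelli group is finitely generated for $g\geq3$. Brendle--Childers--Margalit \cite{BCM} showed that $H_{g-1}(\SI_g;\Z)$ has infinite rank for $g\geq 2$, so $\SI_3$ is not finitely presented.

The work closest to ours in method is that of Gaifullin \cite{gaifullin}. He proves that the homology of the Torelli group is finitely generated in a stable range by combining the unipotence of the action of transvections with Tavgen's bounded generation theorem. Section~\ref{sec:tame} gives a nonabelian counterpart of unipotence. To obtain finite generation of a group rather than of its homology we must also control relations, and this is done in Sections~\ref{sec:short} and~\ref{sec:zero}.

We borrow several other ideas. Combining the Bieri--Neumann--Strebel invariant with symmetries of the character sphere is due to Ershov--He \cite{EH} and Church--Ershov--Putman \cite{CEP}. Our use of circle-valued functions is modeled on the complex of cycles of Bestvina--Bux--Margalit \cite{BBM}; see also Hatcher--Margalit \cite{HM}. Lemma~\ref{lem:K2} is a stability statement of the kind studied by Stein \cite{stein}, and passing to a nonstandard ring to get uniform bounds follows Carter--Keller--Paige \cite{morris}. The finite-index argument in Section~\ref{sec:level} follows Singh--Venkataramana \cite{SV}.

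\section{The Burau representation and the stabilizer of an arc}\label{sec:back}

Here we fix notation, list the results that we quote repeatedly, and describe how the stabilizer of an arc acts on homology. Unless stated otherwise, $n=2g+1$ is odd.

\subsection{The symplectic representation}
Let $X_n\to D_n$ be the double cover branched over the marked points, and let $\iota$ be its deck transformation. The lattice $V_n=H_1(X_n;\Z)\cong\Z^{2g}$ carries the intersection form $\ia$. The representation $\rho$ is the sum of a trivial representation and the action of $\B_n$ on $V_n$ \cite[Section 2.1]{BM}, and from now on $\rho$ denotes the latter. For $k\leq n$ we regard $D_k$ as a disk in $D_n$ around $p_1,\dots,p_k$. Then $\BI_k=\B_k\cap\BI_n$, and $V_k\subseteq V_n$ when $k$ is odd.

For vectors $v$ and $u\perp w$, set
\[
\tau_v(x)=x+\ia(x,v)v,\qquad E_{u,w}(x)=x+\ia(x,u)w+\ia(x,w)u .
\]
If $u_1,\dots,u_r$ are pairwise orthogonal, then
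\begin{equation}\label{eq:expand}
\tau_{\lambda_1u_1+\dots+\lambda_ru_r}=\prod_i\tau_{u_i}^{\lambda_i^2}\ \prod_{i<j}E_{u_i,u_j}^{\lambda_i\lambda_j},
\end{equation}
and all factors commute. We also have
\begin{equation}\label{eq:heis}
E_{u,w}E_{u,w'}=E_{u,w+w'}\,\tau_u^{\ia(w',w)},\qquad E_{u,u}=\tau_u^2 .
\end{equation}
For primitive $u$, the \emph{Heisenberg group} of $u$ consists of the symplectic maps that fix $u$ and act trivially on $u^\perp/u$. Its elements are the $E_{u,w}\tau_u^j$. Given a symplectic basis $e_{\pm1},\dots,e_{\pm g}$, the \emph{root subgroups} of $\Sp_{2g}(\Z)$ are the $\langle\tau_{e_i}\rangle$ and the $\langle E_{e_i,e_j}\rangle$ with $j\neq\pm i$. The positive root subgroups generate a unipotent group $U^+$, and every unipotent subgroup of $\Sp_{2g}(\Z)$ is conjugate into $U^+$.

A curve in $D_n$ is \emph{even} if it surrounds a positive even number of marked points. An even curve $e$ has two lifts to $X_n$. Either lift defines a class $[e]\in V_n$, well defined up to sign, and $\rho(T_e)=\tau_{[e]}^2$. If $c$ bounds a disk with an odd number of marked points, then $\rho(T_c)$ is $-I$ on the homology of the preimage of that disk and is $I$ on the orthogonal complement. An \emph{arc} is an embedded arc joining two marked points. For an arc $a$, we write $T_a$ and $[a]$ for the twist and the class of the even curve around $a$. The half-twist about $a$ maps to $\tau_{[a]}$.

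\begin{theorem}\label{thm:known}
The following statements hold.
\begin{enumerate}
\item \textup{(Arnol'd \cite{arnold}, A'Campo \cite{acampo})} The group $\Gamma=\rho(\PB_n)$ is the level two subgroup $\Sp(V_n)[2]$.
\item \textup{(\cite[Section 5]{BM})} Every primitive vector of $V_n$ is the class of an even curve.
\item \textup{(\cite[Theorem C and the remark after it]{BMP})} For every $n$, odd or even, $\BI_n$ is generated by the $T_c^2$ with $c$ surrounding 3 or 5 marked points.
\item \textup{(Tavgen \cite{tavgen})} For $g\geq2$, the group $\Sp_{2g}(\Z)$ is a product of finitely many root subgroups, repetitions allowed.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:lift}
Let $e_1,\dots,e_r$ be even curves bounding disjoint disks, and let $v$ lie in the span of the $[e_i]$. Then $\tau_v^2$ is the image of a pure braid supported outside the interiors of these disks.
\end{lemma}

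\begin{proof}
A curve that avoids the disks and surrounds the $i$th and $j$th, and no other marked points, has class $\pm[e_i]\pm[e_j]$. The twists about such curves and about the $e_i$ therefore realize all $\tau_{[e_i]}^2$ and $E_{[e_i],[e_j]}^2$. Now apply \eqref{eq:expand}.
\end{proof}

\subsection{The stabilizer of an arc}
For an arc $a$, let $G_a$ be its stabilizer in $\PB_n$. Let $U_a\trianglelefteq G_a$ consist of the elements that become trivial when both endpoints of $a$ are forgotten.

All arcs are equivalent under $\B_n$, so suppose that $a$ is the segment from $p_{n-1}$ to $p_n$. Put $k=n-2$ and $u=[a]$, so that $u^\perp=V_k\oplus\Z u$. Collapsing $a$ to a marked point identifies $G_a/\langle T_a\rangle$ with $\PB_{k+1}=F\rtimes\PB_k$, where $F=\langle\zeta_1,\dots,\zeta_k\rangle$ is the free point pushing group. It identifies $U_a/\langle T_a\rangle$ with $F$. In particular $U_a$ is finitely generated and $G_a=U_a\rtimes\PB_k$.

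\begin{lemma}\label{lem:arc}
With this notation we have:
\begin{enumerate}
\item $U_a$ acts trivially on $u^\perp/u$, and each $\zeta_i$ negates $u$, so $\rho(U_a)$ is virtually unipotent;
\item $\rho(U_a)$ contains $\tau_u^2$ and $E_{u,w}^2$ for all $w\perp u$;
\item $G_a\cap\BI_n=(U_a\cap\BI_n)\rtimes\BI_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $\zeta_i$ is represented by $T_c^{\pm1}$, where $c$ surrounds $a$ and $p_i$. This gives (1), and (3) follows because $u^\perp/u\cong V_k$. For (2), let $e$ be an even curve in $D_k$, and let $e'$ surround exactly $e$ and $a$. The push $T_{e'}T_e^{-1}$ lies in $U_a$, and
\begin{equation}\label{eq:push}
\rho(T_{e'}T_e^{-1})=E_{u,[e]}^{\pm2}\,\tau_u^2 .
\end{equation}
The classes $[e]$ span $V_k$ and $\rho(T_a)=\tau_u^2$, so (2) follows from \eqref{eq:heis}.
\end{proof}

\section{Pushing an arc}\label{sec:push}

The group $U_a\cap\BI_n$ is free of infinite rank for $n\geq 5$. In this section we show that it becomes finitely generated once finitely many elements of $\BI_{n-2}$ are adjoined. We keep the notation of Lemma~\ref{lem:arc}.

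\begin{proposition}\label{prop:push}
Let $n\geq7$ be odd. There is a finitely generated $L\leq\BI_{n-2}$ such that $(U_a\cap\BI_n)\rtimes L$ is finitely generated.
\end{proposition}

\p{The BNS invariant}
Let $Q$ be a finitely generated group and $\chi:Q\to\R$ a nonzero homomorphism. We call $\chi(q)$ the \emph{height} of $q$. The ray of $\chi$ belongs to $\Sigma^1(Q)$ if the vertices of nonnegative height span a connected subgraph of the Cayley graph. Bieri--Neumann--Strebel \cite{BNS} proved three facts about this set. It does not depend on the finite generating set. It is open in the sphere of rays. Finally, a subgroup $K\geq[Q,Q]$ is finitely generated if and only if every nonzero $\chi$ vanishing on $K$ lies in $\Sigma^1(Q)$.

We use the following form of the standard criterion for membership. Suppose that $Q$ is generated by a finite set $X\cup Z$, with $\chi>0$ on $X$ and $\chi=0$ on $Z$. Call $x,x'\in X$ \emph{linked} if they are joined by a path whose vertices have positive height. This is an equivalence relation. If a closed path has a unique lowest vertex $q$, with neighbors $qx$ and $qx'$, then $x$ and $x'$ are linked.

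\begin{lemma}\label{lem:criterion}
If all elements of $X$ are linked and each element of $Z$ commutes with some element of $X$, then $\chi\in\Sigma^1(Q)$.
\end{lemma}

\begin{proof}
Fix a linking path for each pair in $X$, and let $\epsilon>0$ be a lower bound for the heights on these paths. Consider a path with endpoints of nonnegative height and with lowest height $h<0$. Replace each edge from $q$ to $qz$ at height $h$ by the path $q,qx,qxz,qz$, where $x\in X$ commutes with $z$. Every vertex $q$ of height $h$ now has neighbors of the form $qx$ and $qx'$, and we bypass $q$ by a translate of a linking path. This removes all vertices of height $h$, and the new vertices have height at least $h+\epsilon$. Finitely many repetitions raise the whole path to nonnegative height.
\end{proof}

\p{An abelian quotient}
Let $G=F\rtimes\B_k=(U_a\rtimes\B_k)/\langle T_a\rangle$. Let $F^+\leq F$ be the subgroup of words of even length, and let $P=F^+\rtimes\BI_k$. By Lemma~\ref{lem:arc}(1), $P$ is the kernel of the action of $G$ on $\Z u\oplus(u^\perp/u)$. So a braid representing an element of $P$ acts as $E_{u,w}\tau_u^j$ with $w\in V_k$, and recording $w$ defines a homomorphism
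\[
\eta:P\to V_k .
\]
It vanishes on $\BI_k$, and $\eta(F^+)$ has finite index in $V_k$ by \eqref{eq:push}. Conjugation by $\B_k$ acts on $\eta$ through $\rho$, and conjugation by $\zeta_i$ negates $\eta$. In particular $\ker\eta$ is normal in $G$ and contains the square of each element of $F\setminus F^+$. Since $\Gamma\cap\langle\tau_u\rangle=\rho(\langle T_a\rangle)$, the group $G_a\cap\BI_n$ maps isomorphically onto $\ker\eta$.

For $L\leq\BI_k$ finitely generated, let $\Sigma(L)$ be the set of rays of nonzero $\chi\in\Hom(V_k,\R)$ with $\chi\circ\eta\in\Sigma^1(F^+\rtimes L)$.

\begin{lemma}\label{lem:onechi}
If $k\geq5$ and $\chi:V_k\to\R$ is injective, then $\chi\in\Sigma(L)$ for some $L$.
\end{lemma}

\begin{proof}
We also write $\chi$ for $\chi\circ\eta$. After inverting all $\sigma_i$ if conventions require it, $\sigma_i$ acts on $F$ by $\zeta_i\mapsto\zeta_i\zeta_{i+1}\zeta_i^{-1}$ and $\zeta_{i+1}\mapsto\zeta_i$. Put
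\[
y=\zeta_1\zeta_2,\qquad d=\zeta_1\zeta_2\zeta_3,\qquad t=\zeta_1\zeta_2\zeta_3\zeta_4 .
\]
By \eqref{eq:push}, the vectors $\eta(y)$ and $\eta(t)$ are linearly independent. Let $\beta=(\sigma_1\sigma_2)^3$, which conjugates $\zeta_1,\zeta_2,\zeta_3$ by $d$ and fixes the other $\zeta_i$. Let $\gamma=d^{-1}\beta$. Then $\beta$ commutes with $d$ and $t$, and $\gamma$ commutes with $d$ and $y$. Moreover
\begin{equation}\label{eq:dsquared}
d^2=\beta^2\gamma^{-2},\qquad \beta^2,\gamma^2\in\ker\eta .
\end{equation}

A \emph{frame} is a $G$-conjugate of the triple $(y,d,t)$. Everything said so far, and the action of $\sigma_3$ used below, transfers to any frame by conjugation, so we use the same letters for an arbitrary frame. Write $\bar y=dyd^{-1}$ and $\bar t=dtd^{-1}$. The group $\Phi=\langle y,d,t\rangle\cap F^+$ is generated by $y,t,\bar y,\bar t,d^2$.

\emph{Step 1: one frame.} Suppose first that $r=\chi(y)$ and $s=\chi(t)$ are positive. They are distinct because $\chi$ is injective. The element $\sigma_3$ commutes with $y$ and $t$. Setting $d_j=\sigma_3^jd\sigma_3^{-j}$, we find
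\[
d_{-1}=yd^{-1}t,\qquad d_0=d,\qquad d_1=td^{-1}y,\qquad d_2=ty^{-1}dt^{-1}y .
\]
Let $X=\{y,t,\bar y^{-1},\bar t^{-1}\}$, and let $Z$ consist of the conjugates of $\beta^2$ and $\gamma^2$ by $\sigma_3^j$ for $-1\leq j\leq2$. Then $\chi>0$ on $X$ and $\chi=0$ on $Z$, and each element of $Z$ commutes with $y$ or $t$. By \eqref{eq:dsquared}, each of the four elements $d_j^2$ is a word in $Z$. In particular $\Phi\leq\langle X,Z\rangle$.

With $\delta=d^2$, we have the following identities in $F$. On the right are the heights of the successive prefixes.
\begin{align*}
d_{-1}^2&=y\,\delta^{-1}\,\bar t\,\bar y\,t &&r,\ r,\ r-s,\ -s,\ 0\\
d_1^2&=t\,\delta^{-1}\,\bar y\,\bar t\,y &&s,\ s,\ s-r,\ -r,\ 0\\
d_2^2&=t\,y^{-1}\,\bar t^{-1}\,\bar y\,\bar t\,\bar y^{-1}\,\delta\,t^{-1}y &&s,\ s-r,\ 2s-r,\ 2s-2r,\ s-2r,\\
&&&\quad s-r,\ s-r,\ -r,\ 0
\end{align*}
Replacing $\delta$ and the $d_j^2$ by words in $Z$ gives three closed paths, each with a unique lowest vertex. In the first it has height $-s$ and links $\bar y^{-1}$ to $t$. In the second it has height $-r$ and links $\bar t^{-1}$ to $y$. In the third, if $s>r$ it has height $-r$ and links $t$ to $y$, while if $r>s$ it has height $s-2r$ and links $\bar t^{-1}$ to $\bar y^{-1}$. Thus all elements of $X$ are linked.

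Now allow any signs. Conjugating by $\beta^{-1}$ and $\gamma$ shows that the four triples $(d^{-i}yd^{i},d,d^{-j}td^{j})$ with $i,j\in\{0,1\}$ are frames. They all have the same group $\Phi$, and one of them has both heights positive. We assign its sets $X$ and $Z$ to the original frame. This set $X$ contains one of $y^{\pm1}$ and one of $t^{\pm1}$.

\emph{Step 2: many frames.} Call two frames adjacent if they have the same $y$ or the same $t$. The centralizers of the standard $y$ and $t$ generate $G$. Indeed, they contain all $\sigma_i$, as well as $y$ and $\gamma$, so the group they generate contains $d$ and $\zeta_3=y^{-1}d$. It follows that the graph of frames is connected.

The standard $\Phi$ contains $\zeta_3^2$ and $\zeta_3\zeta_4$, whose normal closure in $G$ is $F^+$. As $F^+$ is finitely generated, there is a finite connected family of frames whose groups $\Phi$ generate $F^+$. Let $X$ and $Z$ now be the unions of the sets assigned to these frames. The sets of adjacent frames have an element of positive height in common, so Lemma~\ref{lem:criterion} applies to $\langle X,Z\rangle$. This is a finitely generated subgroup of $P$ containing $F^+$, so it has the form $F^+\rtimes L$ with $L$ finitely generated.
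\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:push}]
Each $\Sigma(L)$ is open. If $L\leq L'$ then $\Sigma(L)\subseteq\Sigma(L')$, because every vertex of $F^+\rtimes L'$ is joined to a vertex of $F^+$ by a path of constant height. The union of the $\Sigma(L)$ is invariant under $\B_k$, and it is nonempty by Lemma~\ref{lem:onechi}.

Every $\B_k$-orbit in the sphere is dense. To see this, identify $\Hom(V_k,\R)$ with $V_k\otimes\R$. If $v\in V_k$ and $\ia(\chi,v)\neq0$, then the rays of $\tau_v^{2j}(\chi)$ converge to those of $v$ and $-v$ as $j$ tends to the two ends of $\Z$. The rays of such $v$ are dense.

So the $\Sigma(L)$ cover the sphere, and by compactness a single $\Sigma(L)$ is the whole sphere. For this $L$, the kernel of $\eta$ on $F^+\rtimes L$ is finitely generated. That kernel is isomorphic to $(U_a\cap\BI_n)\rtimes L$.
\end{proof}

\section{Conjugating by unipotent braids}\label{sec:tame}

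Fix an odd $n\geq7$ and write $N=\BI_n$. A subset of $N$ is \emph{small} if it lies in a finitely generated subgroup of $N$. Our aim is to show that $N$ is small, and Proposition~\ref{prop:push} shows that every $U_a\cap N$ is small.

A subset $B\subseteq\B_n$ is \emph{tame} if $\{bxb^{-1}:b\in B\}$ is small for each $x\in N$. In that case, for each finitely generated $H\leq N$ there is a finitely generated $H'\leq N$ containing $bHb^{-1}$ for all $b\in B$. In particular $BH\subseteq H'B$. Finite sets and small sets are tame, and so are finite unions and finite products of tame sets. This section is devoted to the following statement.

\begin{proposition}\label{prop:tame}
If $P\leq\PB_n$ is finitely generated and $\rho(P)$ is virtually unipotent, then $P$ is tame and $P\cap N$ is small.
\end{proposition}

The main case is that of a transvection.

\begin{lemma}\label{lem:transvection}
If $t\in\PB_n$ and $\rho(t)=\tau_v^2$ for some $v\in V_n$, then $\langle t\rangle$ is tame.
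\end{lemma}

\begin{proof}
We prove the following by induction on odd $k\leq n$, with smallness always measured in $N$:
\begin{itemize}
\item[$(*_k)$] if $t\in\PB_k$ maps to $\tau_v^2$ with $v\in V_k$, and $x\in\BI_k$, then the set $\{t^jxt^{-j}:j\in\Z\}$ is small.
\end{itemize}
This is clear if $k=3$, since $\BI_3$ is cyclic. It is also clear if $v=0$. So let $k\geq5$ and $v\neq0$.

By a \emph{lift} we mean an element of $\PB_k$ that maps to $\tau_v^2$. Call two lifts $t$ and $t'$ \emph{equivalent} if $\{(t')^jt^{-j}:j\in\Z\}$ is small. This is an equivalence relation, and $\BI_k$ permutes its classes by conjugation. If $t'=xt$, then $(t')^jt^{-j}$ is a product of conjugates of $x^{\pm1}$ by powers of $t$. So $t$ and $t'$ are equivalent whenever these conjugates form a small set.

It suffices to find one class that is fixed by $\BI_k$. Indeed, if $t$ is equivalent to $xtx^{-1}$ for all $x\in\BI_k$, then $(*_k)$ holds for $t$. Then all lifts are equivalent, so the same reasoning applies to each of them.

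\emph{Step 1: an arc $a$ in $D_k$ with $[a]\perp v$ determines a class, and disjoint such arcs determine the same class.}
We may assume that $a$ is in the standard position of Lemma~\ref{lem:arc}, applied to $D_k$. Then $v\in V_{k-2}\oplus\Z[a]$. By Theorem~\ref{thm:known}(2) and Lemma~\ref{lem:lift}, some lift $t$ fixes $a$.

Let $xt$ be another lift fixing $a$. Let $t_0\in\PB_{k-2}$ and $x_0\in\BI_{k-2}$ be obtained from $t$ and $x$ by forgetting the endpoints of $a$. The braid $t_0$ acts on $[a]^\perp/[a]\cong V_{k-2}$ as $\tau_{v_0}^2$, where $v_0$ is the image of $v$. By Lemma~\ref{lem:arc}(3),
\[
t^jxt^{-j}\in(U_a\cap N)\cdot t_0^jx_0t_0^{-j}.
\]
These elements form a small set by Proposition~\ref{prop:push} and $(*_{k-2})$. So all lifts fixing $a$ are equivalent.

If $a$ and $a'$ are disjoint and orthogonal to $v$, then after a change of coordinates $v\in V_{k-4}\oplus\Z[a]\oplus\Z[a']$. As before, some lift fixes both arcs, so they determine the same class.

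\emph{Step 2: systems of curves.} A \emph{system} is a collection of disjoint, pairwise non-isotopic even curves in $D_k$ whose classes span a subgroup containing $v$. There are arcs disjoint from any given system, and they are orthogonal to $v$. We claim that they all determine the same class.

If the system is a single curve $e$, then a power of $T_e$ is a lift that fixes all of these arcs. Otherwise at least two complementary regions contain two or more marked points. We may take two innermost disks, or, if the curves are nested, the innermost disk and the adjacent annulus. Any two of the arcs are then disjoint, or are both disjoint from a third, and the claim follows from Step 1.

So each system determines a class. Two disjoint systems determine the same class, since some arc avoids both.

\emph{Step 3: circle-valued functions.} Let $\mathcal F$ be the set of smooth maps $f:X_k\to\R/\Z$ that vanish on the boundary, satisfy $f\circ\iota=-f$, and induce $\ia(v,\cdot)$ on homology. Since $\iota$ acts by $-I$ on homology, such a map can be obtained by integrating an $\iota$-anti-invariant closed 1-form that vanishes near the boundary.

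Let $\theta\in(0,1/2)$ be a regular value of $f\in\mathcal F$. The level set $f^{-1}(\theta)$ represents $\pm v$ and is disjoint from its image under $\iota$. So it projects homeomorphically to a collection of disjoint curves in $D_k$, each surrounding an even number of marked points. Discarding trivial and repeated curves leaves a system. Different regular values in $(0,1/2)$ give disjoint systems, so $f$ determines a class of lifts.

Any two elements of $\mathcal F$ differ by the reduction of an anti-invariant real function $h$ vanishing on the boundary. So they are joined by a path $f+sh$ in $\mathcal F$. A regular value stays regular for nearby $s$, and its level set moves by an isotopy that avoids the branch points. The class is therefore locally constant along the path, and so it does not depend on $f$.

Finally, represent an element of $\BI_k$ by a diffeomorphism that is the identity near the boundary and the marked points. Its lift to $X_k$ preserves $\mathcal F$, and the construction above is equivariant. So the class is fixed by $\BI_k$.
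\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tame}]
Call $\Lambda\leq\Gamma$ \emph{good} if the conclusion holds for all finitely generated $P\leq\PB_n$ with $\rho(P)\leq\Lambda$. The trivial group is good, and so is any subgroup of a good group. A group with a good subgroup of finite index is good.

Suppose that $\Lambda$ is finitely generated and good, that $t\in\PB_n$ generates a tame subgroup, and that $\rho(t)$ normalizes $\Lambda$. We claim that $\langle\Lambda,\rho(t)\rangle$ is good. We may assume that no nonzero power of $\rho(t)$ lies in $\Lambda$. Enlarging $P$, we may also assume that $P=\langle Q,t\rangle$, where $Q$ is finitely generated and $\rho(Q)=\Lambda$.

There is a finite set $Y\subseteq N$ with $t^{\pm1}Qt^{\mp1}\leq\langle Q,Y\rangle$. The group $Q^+$ generated by $Q$ and all $t^jYt^{-j}$ is normalized by $t$. Since $\langle t\rangle$ is tame, $Q^+$ lies in a finitely generated group $Q'$ with $\rho(Q')=\Lambda$. Thus $P\subseteq Q'\langle t\rangle$ is tame, and $P\cap N\leq Q'\cap N$ is small. This proves the claim.

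By the claim and Lemma~\ref{lem:transvection}, any group generated by finitely many commuting elements $\tau_v^2$ is good. Since $E_{u,w}^2=\tau_{u+w}^2\tau_u^{-2}\tau_w^{-2}$, every pure braid that maps to the square of a root element, for any symplectic basis, generates a tame subgroup. The group $\Gamma\cap U^+$ is built up by adjoining the squares of the positive root elements in order of decreasing root height, and each of these normalizes the group generated by the previous ones. So $\Gamma\cap U^+$ is good for every symplectic basis. Hence every virtually unipotent subgroup of $\Gamma$ is good.
\end{proof}

\section{Short relations in the symplectic group}\label{sec:short}

This section concerns only $\Sp_{2g}(\Z)$. We show that a short relation among root elements can be moved into $\Sp_4(\Z)$ by a bounded number of commutator relations.

Let $\F$ be the free group on letters $x_\alpha$ indexed by the roots of type $C_g$. Let $\pi:\F\to\Sp_{2g}(\Z)$ send each letter to a generator of the corresponding root subgroup. The \emph{syllable length} of an element of $\F$ is the least number of powers of letters needed to write it. For $\beta\neq-\alpha$ and $r,s\in\Z$, the Chevalley commutator formula writes $\pi([x_\alpha^r,x_\beta^s])$ in terms of the roots $i\alpha+j\beta$ with $i,j>0$. We call the resulting elements of $\ker\pi$, and their inverses, \emph{Steinberg relators}. Let $W$ be the span of the last two hyperbolic pairs of the basis, and let $\F_W\leq\F$ be generated by the letters for the root subgroups of $\Sp(W)$.

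\begin{proposition}\label{prop:short}
Let $g\geq3$. For each $j$ there is a $j'$ such that every $w\in\ker\pi$ of syllable length at most $j$ can be written as
\[
w=(w_1r_1w_1^{-1})\cdots(w_lr_lw_l^{-1})\,w' ,
\]
where $l\leq j'$, the $r_i$ are Steinberg relators, the $w_i$ have syllable length at most $j'$, and $w'\in\F_W$.
\end{proposition}

\p{Steinberg groups}
For a commutative ring $R$, the Steinberg group $\St(C_g,R)$ is the free product of copies $\{x_\alpha(r):r\in R\}$ of the additive group of $R$, modulo the commutator relations. The kernel of $\St(C_g,R)\to\Sp_{2g}(R)$ is denoted by $K_2(C_g,R)$. The subgroup generated by the positive root subgroups, for any choice of positive roots, maps injectively to $\Sp_{2g}(R)$.

We quote two theorems. For $g\geq3$ and any $R$, the group $K_2(C_g,R)$ is central; see Lavrenov--Sinchuk--Voronetsky \cite{LSV}. Also, $K_2(C_g,\Z/2)$ is trivial; see Steinberg \cite[Section 6, Theorem 9]{steinberg}.

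We will also need an elementary fact. A \emph{hyperbolic plane} $\Pi$ is the span of two vectors with intersection number 1. We let $\Sp(\Pi)$ act trivially on $\Pi^\perp$.

\begin{lemma}\label{lem:plane}
Let $e,v\in\Z^{2g}$ be primitive, with $v\equiv e$ modulo $2$ and $\ia(e,v)\neq0$. Then there are a hyperbolic plane $\Pi$ and an $\omega\in\Sp(\Pi)$ with $\omega(e)=v$.
\end{lemma}

\begin{proof}
Write $v-e=cz$ with $z$ primitive. Then $c$ is even and $q=\ia(e,z)\neq0$. Write $e=\lambda z+\mu z_1$, where $z,z_1$ is a basis of a summand. For any $j\in\Z$ there is a $z'$ with $\ia(z,z')=1$ and $\ia(z_1,z')=j$. Let $\Pi$ be the span of $z$ and $z'$.

The vectors $e$ and $v$ have the same component in $\Pi^\perp$, so it is enough to make their components in $\Pi$ primitive. This happens when $\lambda+\mu j$ and $\lambda+c+\mu j$ are prime to $q$. A prime dividing both $q$ and $\mu$ divides neither number, since $e$ and $v$ are primitive. Any other prime factor of $q$ excludes at most two residues of $j$, and the prime 2 excludes only one. So a suitable $j$ exists.
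\end{proof}

Let $R$ be the ultrapower of $\Z$ with respect to a nonprincipal ultrafilter on $\mathbb N$. By \L o\'s's theorem, every first-order statement about $\Z$ holds for $R$. This applies to Lemma~\ref{lem:plane}, to Theorem~\ref{thm:known}(4), and to the linear algebra used below. Over $R$, primitive means unimodular, and $\tau_z^r$ is the map $x\mapsto x+r\,\ia(x,z)z$.

\begin{lemma}\label{lem:K2}
For $g\geq3$, the map $K_2(C_{g-1},R)\to K_2(C_g,R)$ is surjective.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the quotient of $\St(C_g,R)$ by the image of $K_2(C_{g-1},R)$. It is a central extension of $\Sp_{2g}(R)$, and we must show that its kernel $A$ is trivial.

Let $P_u\leq\Sp_{2g}(R)$ denote the stabilizer of a primitive vector $u$, and let $e=e_1$. The group $P_e$ is the semidirect product of the Heisenberg group of $e$ and $\Sp_{2g-2}(R)$. By the definition of $\mathcal E$, the subgroup of $\mathcal E$ generated by the root subgroups that fix $e$ maps isomorphically onto $P_e$. This gives a section $s_e:P_e\to\mathcal E$. Conjugating it gives a section $s_u:P_u\to\mathcal E$ for every primitive $u$. These sections are well defined and are permuted by conjugation, because $A$ is central.

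\emph{Step 1: if $z\perp u$ are primitive and $\tau=\tau_z^r$, then $s_u(\tau)=s_z(\tau)$.}
We may assume that $u$ and $z$ lie in the Lagrangian $L$ spanned by $e_1,\dots,e_g$. The group $U_L$ of symplectic maps fixing $L$ pointwise contains $\tau$. Its lift $s_e(U_L)$ is generated by root subgroups, and it is normalized by the root subgroups of $\SL(L)$. Since $g\geq3$, any primitive vector of $\Z^g$ can be carried to $e$ by a bounded number of elementary operations. So the root subgroups of $\SL(L)$ generate a group that is transitive on the primitive vectors of $L$. Hence $s_u=s_e=s_z$ on $U_L$. We write $\hat\tau$ for the common lift.

\emph{Step 2: if $\Pi$ is a hyperbolic plane and $\omega\in\Sp(\Pi)$, then $s_u(\omega)$ is the same for all primitive $u\in\Pi^\perp$.}
The group $\Sp(\Pi^\perp)$ is transitive on these $u$, so it suffices to show that its lifts commute with the lifts of $\omega$. By Theorem~\ref{thm:known}(4), it is generated by maps $\tau_z^r$ with $z\in\Pi^\perp$ primitive. Such a map commutes with $\omega$, and both lie in $P_z$, so their images under $s_z$ commute. We write $\hat\omega$ for the common lift.

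\emph{Step 3: if $u\perp e$ is primitive, then $s_u=s_e$ on $P_u\cap P_e$.}
This intersection is the pointwise stabilizer of an isotropic summand of rank $i\in\{1,2\}$. So it is the semidirect product of a product of root subgroups and $\Sp_{2g-2i}(R)$. It is therefore generated by maps $\tau_z^r$ with $z$ primitive and orthogonal to $u$ and $e$, together with, if $g-i=1$, a group $\Sp(\Pi)$ with $\Pi$ orthogonal to $u$ and $e$. Now apply Steps 1 and 2.

\emph{Step 4: $A$ is trivial.}
Let $\kappa\in A$. Since $R/2R=\Z/2$ and $K_2(C_g,\Z/2)=1$, the element $\kappa$ lies in the normal closure of the $x_\alpha(2r)$. Root subgroups for roots of the same length are conjugate in $\mathcal E$. So it follows from Step 1 and \eqref{eq:expand} that
\[
\kappa=\hat\tau_l\cdots\hat\tau_1,\qquad \tau_i=\tau_{z_i}^{2r_i},\quad z_i\text{ primitive}.
\]
By avoiding finitely many hyperplanes, choose a primitive $v_0\equiv e$ modulo 2 such that none of the vectors $v_i=\tau_i\cdots\tau_1(v_0)$ is orthogonal to $e$. Note that $v_l=v_0$. By Lemma~\ref{lem:plane} there are $\omega_i\in\Sp(\Pi_i)$ with $\omega_i(e)=v_i$. We make the same choice of $\Pi_i$ and $\omega_i$ whenever two of the $v_i$ coincide.

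The span of $\Pi_{i-1}$, $\Pi_i$, $z_i$, and $e$ has rank at most 5. Indeed, if $v_i=v_{i-1}$ then the two planes agree. Otherwise a nonzero multiple of $z_i$ equals $(v_i-e)-(v_{i-1}-e)$, which lies in $\Pi_i+\Pi_{i-1}$. As $2g\geq6$, some primitive $u$ is orthogonal to this span. The map $\omega_i^{-1}\tau_i\omega_{i-1}$ fixes $u$ and $e$, so Steps 1--3 give
\[
\hat\omega_i^{-1}\hat\tau_i\hat\omega_{i-1}=s_u(\omega_i^{-1}\tau_i\omega_{i-1})\in s_e(P_e).
\]
Multiplying these elements, we find that $\kappa=\hat\omega_0^{-1}\kappa\hat\omega_0$ lies in $s_e(P_e)$. Hence $\kappa=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:short}]
Suppose that the statement fails for some $j$, and let $w^{(i)}$ be a counterexample for $j'=i$. After passing to a subsequence, the $w^{(i)}$ involve the same sequence of letters. Their exponents then define a word $w$ in the $x_\alpha(R)$ that represents an element of $K_2(C_g,R)$.

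By repeated use of Lemma~\ref{lem:K2}, this element comes from $K_2(C_2,R)$. So in the free product of the groups $x_\alpha(R)$, the word $w$ is a finite product of conjugates of commutator relators, followed by a word in the roots of $\Sp(W)$. This identity follows from finitely many equations in $R$, so it specializes to an identity in $\F$ for infinitely many $i$. For large $i$ this contradicts the choice of $w^{(i)}$.
\end{proof}

\section{Finite generation at level zero}\label{sec:zero}

We now prove Theorem~\ref{thm:torelli}. As in Section~\ref{sec:tame}, let $n=2g+1\geq7$ and $N=\BI_n$.

Let $D'\subseteq D_n$ be a round disk containing $p_5,\dots,p_n$. Let $V'\subseteq V_n$ be the homology of its preimage, and choose the symplectic basis of Section~\ref{sec:short} so that $W=(V')^\perp$. Let $M\leq\PB_n$ be generated by the Dehn twists about the even curves that lie outside $D'$. Collapsing $D'$ to a marked point identifies $W$ with $V_5$ and maps $M$ onto $\PB_5$. Hence
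\[
\rho(M)=\Sp(W)[2].
\]
The group $M$ commutes with every braid supported in $D'$. Thus the following proposition implies that the conjugacy class of any element of $N$ supported in $D'$ is small.

\begin{proposition}\label{prop:decomp}
There is a tame set $Y$ with $\PB_n=YM$.
\end{proposition}

We first transfer Proposition~\ref{prop:short} to the braid group.

\begin{lemma}\label{lem:transfer}
Let $Y$ be a finite product of finitely generated subgroups of $\PB_n$, each with virtually unipotent image. Then $Y\cap NM\subseteq HM$ for some finitely generated $H\leq N$.
\end{lemma}

\begin{proof}
The group $\F'=\pi^{-1}(\Gamma)$ is normal and of finite index in $\F$. Since $\F_W$ is a free factor of $\F$, the group $\F_W\cap\F'$ is a free factor of $\F'$. So there is a homomorphism $\lambda:\F'\to\PB_n$ with $\rho\circ\lambda=\pi$ and $\lambda(\F_W\cap\F')\leq M$. Call a subset of $\F$ \emph{short} if its elements have bounded syllable length. We make three observations.

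\emph{(a) If $A\subseteq\F'$ is short, then $\lambda(A)$ is tame.}
Split each exponent into an even number and a remainder in $\{0,1\}$, and move the remainders to the right. This shows that $A$ lies in a finite union of sets $\langle y_1\rangle\cdots\langle y_l\rangle w$, where $w\in\F'$ and each $y_i$ is conjugate in $\F$ to the square of a letter. Each $\langle\lambda(y_i)\rangle$ is tame by Proposition~\ref{prop:tame}.

\emph{(b) If $A\subseteq\F$ is short, then the elements $\lambda(wrw^{-1})$, with $w\in A$ and $r$ a Steinberg relator, form a small set.}
By (a), we may assume that $w$ is one of finitely many coset representatives for $\F'$. We may also fix the pair of roots $\alpha,\beta$ of the relator. Let $\F_{\alpha\beta}$ be generated by the letters of the roots $i\alpha+j\beta$ with $i,j\geq0$. The elements in question lie in $N$ and in $\lambda(w\F_{\alpha\beta}w^{-1}\cap\F')$. The latter group is finitely generated with unipotent image, so Proposition~\ref{prop:tame} applies.

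\emph{(c) We have $Y\subseteq H_0\lambda(A)$ for some short $A\subseteq\F'$ and some finitely generated $H_0\leq N$.}
Finite sets have this property, and by (a) it is preserved by finite unions and products. So it suffices to treat a finitely generated group $P$ with unipotent image. Let $\F_+$ be generated by the letters of the positive roots, and choose $w\in\F$ with $\rho(P)\leq\pi(w\F_+w^{-1})$. Let $Q=\lambda(w\F_+w^{-1}\cap\F')$. Every element of $U^+$ is a product of $g^2$ powers of root elements. So there is a short $A\subseteq w\F_+w^{-1}\cap\F'$ with $\rho(P)\subseteq\pi(A)$. Then $P\subseteq(\langle P,Q\rangle\cap N)\lambda(A)$, and $\langle P,Q\rangle\cap N$ is small by Proposition~\ref{prop:tame}.

Now let $y\in Y\cap NM$, and write $y=h\lambda(w)$ as in (c). Then $\pi(w)\in\Sp(W)[2]$. By Theorem~\ref{thm:known}(4) for $\Sp(W)$, there is a $w_0\in\F_W\cap\F'$ with $\pi(w_0)=\pi(w)$ whose syllable length is bounded independently of $y$. Apply Proposition~\ref{prop:short} to $ww_0^{-1}$. The final factor $w'$ lies in $\F_W\cap\ker\pi$, so $\lambda(w'w_0)\in M$. By (b), the other factors map into a finitely generated $H_1\leq N$ that does not depend on $y$. So $y\in\langle H_0,H_1\rangle M$.
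\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decomp}]
Let $B$ be the union of the groups $U_a$, where $a$ runs over a finite set $\mathcal A$ of arcs in $D'$. The set $B$ is closed under inverses. It is tame by Lemma~\ref{lem:arc}(1) and Proposition~\ref{prop:tame}. Since $M$ fixes each arc in $D'$, it normalizes $B$. We claim that for $\mathcal A$ large enough:
\begin{enumerate}
\item[(i)] $B\cup M$ generates $\PB_n$, and
\item[(ii)] $\Gamma=\rho(B^lM)$ for some $l$, where $B^l$ is the set of products of $l$ elements of $B$.
\end{enumerate}

For (i), put into $\mathcal A$ the arcs of the $a_{ij}$ with $5\leq i<j$. Then $\langle B,M\rangle$ contains these $a_{ij}$, and hence $T_{\partial D'}$. It also contains the $a_{ij}$ with $i<j\leq4$.

Now fix $i\leq4$. The elements $a_{i5},\dots,a_{in}$ push $p_i$ around single points. Multiplied in the appropriate order, two consecutive ones push $p_i$ around the segment $a$ from $p_j$ to $p_{j+1}$, and this product lies in $U_a$. The product of all of them pushes $p_i$ around $D'$, and it lies in $M\langle T_{\partial D'}\rangle$. As $n-4$ is odd, we can cancel consecutive pairs from the full product to obtain $a_{i5}$. The pairs then give the remaining $a_{ij}$. This proves (i).

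For (ii), first consider any $v\in V_n$. Write $v=v'+w$ with $v'\in V'$ and $w\in W$. By Theorem~\ref{thm:known}(2), $v'$ is a multiple of the class of an even curve in $D'$. Join the marked points inside that curve in pairs by disjoint arcs $b_1,\dots,b_r$ lying inside it. Then $v'$ lies in the span of the $[b_i]$. By \eqref{eq:expand} and Lemma~\ref{lem:arc}(2),
\[
\langle\tau_v^2\rangle\subseteq\rho(U_{b_1}\cdots U_{b_r}M).
\]
By Theorem~\ref{thm:known}(4) and \eqref{eq:expand}, $\Sp(V_n)$ is a finite product of groups $\langle\tau_v\rangle$. Splitting exponents by parity, we see that $\Gamma$ is a finite union of sets $\langle\tau_{v_1}^2\rangle\cdots\langle\tau_{v_s}^2\rangle\gamma$ with $\gamma\in\Gamma$. Add to $\mathcal A$ the arcs needed for these finitely many vectors. Using (i) for the elements $\gamma$, we find that $\Gamma=\rho((B\cup M)^l)$ for some $l$. Since $M$ normalizes $B$, this gives (ii).

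Let $b\in B^{l+1}$. By (ii) there is a $b'\in B^l$ with $(b')^{-1}b\in B^{2l+1}\cap NM$. By Lemma~\ref{lem:transfer}, this set lies in $H_1M$ for some finitely generated $H_1\leq N$. As $B^l$ is tame, there is a finitely generated $H\leq N$ with
\[
B^{l+1}\subseteq B^lH_1M\subseteq HB^lM .
\]
The set $\Omega=HB^lM$ therefore satisfies $\Omega B=HB^{l+1}M\subseteq\Omega$ and $\Omega M=\Omega$. By (i), $\Omega=\PB_n$. We take $Y=HB^l$.
\end{proof}

\p{Passing to the sphere}
For odd $n\geq5$, cap $D_n$ by a disk with one marked point $\infty$. This gives a homomorphism from $\B_n$ to the mapping class group $\Mod(S_{0,n+1})$ of the marked sphere. Its kernel is $\langle T_{\partial D_n}\rangle$ and its image is the stabilizer of $\infty$.

Consider the mapping classes whose lifts to the closed branched double cover act by $\pm I$ on homology. They fix every marked point, as one sees from the action modulo 2. Since $\rho(T_{\partial D_n})=-I$, they form exactly the image of $\BI_n$. Thus $\BI_n/\langle T_{\partial D_n}^2\rangle$ is a normal subgroup of $\Mod(S_{0,n+1})$.

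\begin{proof}[Proof of Theorem~\ref{thm:torelli}]
By the discussion in the introduction, we need only show that $\BI_n$ is finitely generated for $n\geq7$.

First let $n$ be odd. If $x\in N$ commutes with $M$, then its conjugacy class in $\PB_n$ is small by Proposition~\ref{prop:decomp}. The same then holds for its conjugacy class in $\B_n$. The disk $D'$ contains at least three marked points, so the $T_c^2$ with $c$ surrounding 3 points form a small set. If $n\geq9$, the same argument applies to curves surrounding 5 points.

If $n=7$, a curve surrounding 5 points cuts off three points of $S_{0,8}$, one of which is $\infty$. So it is the image of a curve surrounding 3 points of $D_7$ under one of seven fixed mapping classes, which exchange $\infty$ with the various $p_i$. These mapping classes normalize $N/\langle T_{\partial D_7}^2\rangle$, so the corresponding $T_c^2$ again form a small set. In all cases, $N$ is finitely generated by Theorem~\ref{thm:known}(3).

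Now let $n\geq8$ be even, and let $e=\partial D_n\subseteq D_{n+1}$. The stabilizer of $e$ in $\PB_{n+1}$ is $\PB_n\times\langle T_{\partial D_{n+1}}\rangle$. The first factor fixes $[e]$ and the generator of the second negates it. So the stabilizer of $e$ in $\BI_{n+1}/\langle T_{\partial D_{n+1}}^2\rangle$ is isomorphic to $\BI_n$.

On the sphere $S_{0,n+2}$, the curve $e$ cuts off two marked points, so it is equivalent to the curve around an arc $a$ in $D_{n+1}$. By normality, $\BI_n$ is a quotient of
\[
G_a\cap\BI_{n+1}=(U_a\cap\BI_{n+1})\rtimes\BI_{n-1}.
\]
This group is finitely generated by Proposition~\ref{prop:push} and the odd case.
\end{proof}

\section{Level $m$ versus level zero}\label{sec:level}

In this section $n$ may be odd or even. The following proposition reduces the infinite family of half-twists in the theorem of Banerjee--Huxford to a fixed finite one.

\begin{proposition}\label{prop:level}
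For $n\geq5$ and $m\geq1$, the group $\B_n[m]$ is generated by $\BI_n$ and the $\sigma_{ij}^m$.
\end{proposition}

We use two classical results. A subgroup of $\Sp_4(\Z)$ that meets every root subgroup nontrivially has finite index (Tits \cite{tits}). Every subgroup of finite index in $\Sp_4(\Z)$ contains a principal congruence subgroup (Bass--Milnor--Serre \cite{BMS}).

\begin{proof}
First let $n=5$. Put $\tau_{ij}=\rho(\sigma_{ij})$, and let $\Delta\leq\Sp_4(\Z)$ be generated by the $\tau_{ij}^m$. We must show that $\rho(\B_5[m])\leq\Delta$. There is a basis $c_1,\dots,c_4$ of $V_5$ with $\rho(\sigma_i)=\tau_{c_i}$, where $\ia(c_i,c_{i+1})=1$ and non-consecutive vectors are orthogonal. The map $\tau_{ij}$ is the transvection along a vector $v_{ij}=c_i\pm c_{i+1}\pm\dots\pm c_{j-1}$.

Let $w=c_1+c_3$. The element $\tau_{c_1}^m\tau_{c_3}^{-m}=E_{w,c_1}^m\tau_w^{-m}$ and its conjugate by $\tau_{c_2}^m$ lie in the Heisenberg group of $w$. They have independent images in $w^\perp/w$, so they generate a subgroup of finite index in it. In the same way, $\Delta$ contains a subgroup of finite index in the Heisenberg group of $w'=c_2+c_4$.

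Since $\ia(w,w')=1$, we may extend $w,w'$ to a symplectic basis. The two Heisenberg groups contain six of the eight root subgroups. Commutators of the form $[E_{w,x}^r,E_{w',x}^s]=\tau_x^{\pm2rs}$ give nontrivial elements of the other two. So $\Delta$ has finite index, and hence it is the intersection of $\Sp_4(\Z)$ with its closure in $\prod_p\Sp_4(\Z_p)$.

The closure of $\langle\tau_{ij}^m\rangle$ is the product over all primes $p$ of the groups $I+m\Z_p(\tau_{ij}-I)$. So the closure of $\Delta$ contains $\prod_p\Delta_p$, where $\Delta_p$ is the closed subgroup of $\Sp_4(\Z_p)$ generated by these ten groups. If $p\nmid m$, then $\Delta_p$ contains $\rho(\B_5)$.

Suppose that $p\mid m$. The matrices $v_{ij}v_{ij}^T$ form a basis for the symmetric integer matrices, as one sees by ordering them according to $j-i$. Equivalently, the $\tau_{ij}-I$ form a basis for $\mathfrak{sp}_4(\Z)$. So for each power $p^l\in m\Z_p$, the group $\Delta_p$ surjects onto the quotient of the level $p^l$ subgroup by the level $p^{l+1}$ subgroup. Hence $\Delta_p$ is the full level $m$ subgroup of $\Sp_4(\Z_p)$. It follows that $\rho(\B_5[m])\leq\Delta$.

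Now let $n\geq5$ be arbitrary, and let $J$ be generated by $\BI_n$ and the $\sigma_{ij}^m$. Redraw the marked points as the vertices of a convex polygon, so that the $\sigma_{ij}$ are the half-twists about its chords. Any five vertices span a pentagon. A neighborhood of this pentagon defines a conjugate of $\B_5$ in which the ten half-twists of the previous case are among the $\sigma_{ij}$. So $J$ contains the corresponding conjugate of $\B_5[m]$.

Given $\sigma_l$ and $\sigma_{ij}$, choose a pentagon containing both chords. We conclude that $\sigma_l^{\pm1}\sigma_{ij}^m\sigma_l^{\mp1}\in J$. Thus $J$ is normal in $\B_n$, and so it contains the $m$th power of every half-twist. By the theorem of Banerjee--Huxford \cite[Theorem A]{BH} stated in the introduction, $J=\B_n[m]$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $n\geq7$. By Theorem~\ref{thm:torelli}, finitely many of the generators in Theorem~\ref{thm:known}(3) suffice to generate $\BI_n$. Let $\mathcal C_n$ be the corresponding set of curves. This settles the case $m=0$, and Proposition~\ref{prop:level} settles the case $m\geq1$.

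For $n=4,5,6$ the statement fails at $m=0$. For $n=3$ and $m\geq3$, the group $\B_3[m]$ surjects onto the free group $\SL_2(\Z)[m]$. The ranks of these free groups are unbounded, so the statement fails for large $m$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{acampo} N. A'Campo. Tresses, monodromie et le groupe symplectique. \emph{Comment. Math. Helv.}, 54:318--327, 1979.

\bibitem{arnold} V. I. Arnol'd. A remark on the branching of hyperelliptic integrals as functions of the parameters. \emph{Funkcional. Anal. i Prilo\v zen.}, 2(3):1--3, 1968.

\bibitem{BH} I. Banerjee and P. Huxford. Generators for the level $m$ congruence subgroups of braid groups. arXiv:2409.09612.

\bibitem{BMS} H. Bass, J. Milnor, and J.-P. Serre. Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\Sp_{2n}$ $(n\geq2)$. \emph{Publ. Math. IH\'ES}, 33:59--137, 1967.

\bibitem{BBM} M. Bestvina, K.-U. Bux, and D. Margalit. The dimension of the Torelli group. \emph{J. Amer. Math. Soc.}, 23:61--105, 2010.

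\bibitem{BNS} R. Bieri, W. D. Neumann, and R. Strebel. A geometric invariant of discrete groups. \emph{Invent. Math.}, 90:451--477, 1987.

\bibitem{BCM} T. Brendle, L. Childers, and D. Margalit. Cohomology of the hyperelliptic Torelli group. \emph{Israel J. Math.}, 195:613--630, 2013.

\bibitem{BMpush} T. Brendle and D. Margalit. Point pushing, homology, and the hyperelliptic involution. \emph{Michigan Math. J.}, 62:451--473, 2013.

\bibitem{BM} T. Brendle and D. Margalit. The level four braid group. \emph{J. Reine Angew. Math.}, 735:249--264, 2018. Updated version, arXiv:1410.7416.

\bibitem{BMP} T. Brendle, D. Margalit, and A. Putman. Generators for the hyperelliptic Torelli group and the kernel of the Burau representation at $t=-1$. \emph{Invent. Math.}, 200:263--310, 2015.

\bibitem{CEP} T. Church, M. Ershov, and A. Putman. On finite generation of the Johnson filtrations. \emph{J. Eur. Math. Soc.}, 24:2875--2914, 2022.

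\bibitem{EH} M. Ershov and S. He. On finiteness properties of the Johnson filtrations. \emph{Duke Math. J.}, 167:1713--1759, 2018.

\bibitem{gaifullin} A. A. Gaifullin. Finite generation, algebraicity, and representation stability for homology of Torelli groups. arXiv:2606.13517.

\bibitem{HM} A. Hatcher and D. Margalit. Generating the Torelli group. \emph{Enseign. Math.}, 58:165--188, 2012.

\bibitem{johnson} D. Johnson. The structure of the Torelli group I: a finite set of generators for $\mathcal I$. \emph{Ann. of Math.}, 118:423--442, 1983.

\bibitem{KM} K. Kordek and D. Margalit. Representation stability in the level 4 braid group. arXiv:1903.03119.

\bibitem{LSV} A. Lavrenov, S. Sinchuk, and E. Voronetsky. Centrality of $\mathrm K_2$ for Chevalley groups: a pro-group approach. \emph{Israel J. Math.}, 262, 2024. arXiv:2009.03999.

\bibitem{mess} G. Mess. The Torelli groups for genus 2 and 3 surfaces. \emph{Topology}, 31:775--790, 1992.

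\bibitem{morris} D. W. Morris. Bounded generation of $\SL(n,A)$ (after D. Carter, G. Keller, and E. Paige). \emph{New York J. Math.}, 13:383--421, 2007.

\bibitem{SV} S. Singh and T. N. Venkataramana. Arithmeticity of certain symplectic hypergeometric groups. \emph{Duke Math. J.}, 163:591--617, 2014.

\bibitem{smythe} N. F. Smythe. The Burau representation of the braid group is pairwise free. \emph{Arch. Math. (Basel)}, 32:309--317, 1979.

\bibitem{stein} M. R. Stein. Stability theorems for $K_1$, $K_2$ and related functors modeled on Chevalley groups. \emph{Japan. J. Math.}, 4:77--108, 1978.

\bibitem{steinberg} R. Steinberg. \emph{Lectures on Chevalley groups}. Yale University, 1968.

\bibitem{tavgen} O. I. Tavgen. Bounded generation of Chevalley groups over rings of algebraic $S$-integers. \emph{Math. USSR-Izv.}, 36:101--128, 1991.

\bibitem{tits} J. Tits. Syst\`emes g\'en\'erateurs de groupes de congruence. \emph{C. R. Acad. Sci. Paris S\'er. A}, 283:693--695, 1976.

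\end{thebibliography}

\end{document}
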